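# The KP-II equation on the cylinder: global well-posedness at the critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Cauchy problem for the KP-II equation
$$\partial_x\big(u_t+\partial_x^3u-3\partial_x(u^2)\big)+3\partial_y^2u=0$$
on $\mathbb R_x\times\mathbb T_y$. Molinet, Saut and Tzvetkov (Ann. IHP Anal. Non Linéaire 28 (2011)) proved global well-posedness in $L^2$. We prove global well-posedness in $H^{s,0}$ for every $s\ge-1/2$, for real data of any size and with no constraint at low frequency. The index $-1/2$ is the scaling index. The solution map is analytic for $s\ge-1/2$ and is not $C^2$ for $s<-1/2$. The starting point is that each transverse Fourier mode is an Ostrovsky wave with negative dispersion. The main steps are Lemmas 3.1 and 5.2.

## 1. Introduction

The KP-II equation was derived by Kadomtsev and Petviashvili [12] for long, weakly transverse waves with small surface tension. We write its Cauchy problem as
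$$u_t+\partial_x^3u+3\partial_x^{-1}\partial_y^2u=3\partial_x(u^2),\qquad u(0)=u_0. \tag{1.1}$$
Solutions independent of $y$ solve the KdV equation. On the cylinder the KdV solitons have finite mass, which makes it a natural setting for their transverse stability [18]. The scaling
$$u^K(t,x,y)=K^{-2}u(K^{-3}t,K^{-1}x,K^{-2}y) \tag{1.2}$$
singles out $s=-1/2$ among the spaces $H^{s,0}=H^s_xL^2_y$.

Bourgain [3] proved global well-posedness in $L^2(\mathbb R^2)$ and $L^2(\mathbb T^2)$. On the plane, after the work of Takaoka and Tzvetkov [21] and Hadac [7], Hadac, Herr and Koch [8] reached $s=-1/2$ locally in time, and globally for small data in the homogeneous space. Isaza and Mejía [11] obtained large global solutions for $s>-1/14$. On the torus, Herr, Schippa and Tzvetkov [9] proved local well-posedness for $s>-1/90$, and showed that the flow is not $C^3$ for $s<-1/4$. On the cylinder, Molinet, Saut and Tzvetkov [19] proved global well-posedness in $L^2$; see [10] for weaker dispersion. To our knowledge, well-posedness of (1.1) on the cylinder has been open for every $s<0$.

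We treat the whole range $s\ge-1/2$. The phase function is
$$\omega(\zeta)=\xi^3-\frac{3\eta^2}{\xi},\qquad \zeta=(\xi,\eta).$$
For fixed $\eta\neq0$ this is the Ostrovsky phase with negative dispersion and rotation parameter $3\eta^2$. Put $p=\eta/\xi$. For $\zeta=\zeta_1+\zeta_2$ we have the identities
$$R(\zeta_1,\zeta_2):=\omega(\zeta)-\omega(\zeta_1)-\omega(\zeta_2)=3\xi\xi_1\xi_2+\frac{3\xi}{\xi_1\xi_2}(\eta_1-p\xi_1)^2, \tag{1.3}$$
$$\omega_\xi=3(\xi^2+p^2),\qquad \omega_\eta=-6p,\qquad \omega_{\xi\xi}=6\xi-6p^2/\xi. \tag{1.4}$$
The two terms in (1.3) have the same sign, so $|R|\ge3|\xi\xi_1\xi_2|$.

Li, Huang and Yan [17] treated the Ostrovsky equation at its endpoint $H^{-3/4}$, building on [2, 6, 15]. They measure sublevel sets of the singular phase, handle separately the region where it degenerates, and use a Besov-type Bourgain space modified near $\xi=0$. Lemma 2.2 has a similar splitting for waves with different rotation parameters, uniformly in those parameters, and our space is also modified near $\xi=0$. No lemma of [17] is used as stated.

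Several ideas are borrowed. The $V^2$ framework and the argument for Lemma 3.1(i) come from [8]. The comparison of lattice and Lebesgue measure, and the splitting of a quadrilinear form, follow Deng, Fan and Zhao [4]; see also [1]. The Miura map was applied to KP-II in [13, 18], and Pompili [20] inverted it on the plane for small critical data. Building Sobolev norms by integration in a spectral parameter goes back to [14, 16]. Here that integral diverges for general data. We overcome this by removing a free low-frequency wave which depends on the spectral parameter.

We now fix notation. For $\lambda\ge1$ let $\mathcal C_\lambda=\mathbb R\times(\mathbb R/2\pi\lambda\mathbb Z)$, and let $\mathcal C_\infty=\mathbb R^2$. Frequencies lie in $\mathbb R\times\lambda^{-1}\mathbb Z$, with measure $\mu=d\xi\times\lambda^{-1}(\text{counting measure})$; for $\lambda=\infty$, $\mu$ is Lebesgue measure. The Fourier transform is unitary. **All implicit constants are independent of $\lambda$.** We put $\langle\xi\rangle=1+|\xi|$, $\|f\|_{H^{s,0}}=\|\langle\xi\rangle^s\hat f\|_{L^2(\mu)}$, and $S(t)=e^{it\omega(D)}$.

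The letters $M,N$ denote numbers in $2^{\mathbb Z}$. A subscript $N$ indicates Fourier support in $A_N=\{N\le|\xi|<2N\}$. We write $P_N$ for the projection to $A_N$, $u_N=P_Nu$ when $u$ is given, and $P_{<N}$ for the projection to $|\xi|<N$. The operator $Q_{\le L}$ has symbol $\chi((\tau-\omega)/L)$, where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. Set $Q_{>L}=1-Q_{\le L}$, $Q_1=Q_{\le1}$, and $Q_L=Q_{\le L}-Q_{\le L/2}$ for dyadic $L\ge2$. We fix a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\psi\subset[-1,1]$.

Let $V$ consist of the right-continuous $u:\mathbb R\to L^2$ which tend to $0$ at $-\infty$ and satisfy
$$\|u\|_V^2=\sup_{t_0<\dots<t_n}\sum_k\|S(-t_k)u(t_k)-S(-t_{k-1})u(t_{k-1})\|_2^2<\infty .$$
For $s\ge-1/2$ and $0<T\le1$ define
$$\|u\|_{Y^s_T}^2=\sum_NN^{-1}\langle N\rangle^{2s+1}\|1_{[0,T)}u_N\|_V^2,$$
$$\|u\|_{X^s_T}=\|P_{<1}u(0)\|_2+\|u-S(t)P_{<1}u(0)\|_{Y^s_T}.$$
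The Banach space $X^s_T$ consists of the $u\in C([0,T];H^{s,0})$ for which this norm is finite. Thus the free low-frequency wave is measured in $L^2$, while the rest carries the weight $|\xi|^{-1/2}$ near $\xi=0$.

A *solution* is a function $u\in X^s_T$ with
$$u=S(t)u_0+\mathcal N(u,u),\qquad \mathcal N(u,v)=3\int_0^tS(t-t')\partial_x(uv)\,dt'.$$
As in [8], $\mathcal N$ is extended by continuity from functions of bounded $\xi$-support (Lemma 3.2). Longer time intervals are obtained by concatenation, and negative times by the reflection $(t,x)\mapsto(-t,-x)$.

Our results are the following.

**Theorem 1.1.** *Let $s\ge-1/2$ and $u_0\in H^{s,0}(\mathbb R\times\mathbb T)$. There are $T>0$ and a neighbourhood of $u_0$ in which every datum has a solution in $X^s_T$. The solution is unique in $X_T^{-1/2}$ and depends analytically on the datum.*

**Theorem 1.2.** *Let $s\ge-1/2$. For every real $u_0\in H^{s,0}(\mathbb R\times\mathbb T)$ the solution is global. For every $T>0$, the solution map from real data in $H^{s,0}$ to $C([-T,T];H^{s,0})$ is real analytic.*

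**Theorem 1.3.** *Let $s<-1/2$ and $T>0$. The solution map has no $C^2$ extension from a neighbourhood of $0$ in $H^{s,0}(\mathbb R\times\mathbb T)$ to $C([0,T];H^{s,0})$.*

Section 2 contains the measure estimates and their consequences. Section 3 proves the bilinear estimates. Theorems 1.1 and 1.2 are proved in Sections 4 and 5. The Appendix gives the example which proves Theorem 1.3.

**Remark.** The proofs of Theorems 1.1 and 1.2 also cover $\lambda=\infty$. There Theorem 1.1 is known [8], and Theorem 1.2 lowers the index of [11] to $-1/2$ in the inhomogeneous spaces. Theorem 1.3 concerns smooth dependence only; we make no claim about mere continuity below $-1/2$.

## 2. Preliminaries

We first compare $\mu$ with Lebesgue measure $|\cdot|$. For $E\subset\mathbb R^2$, let $\ell(E)$ be the supremum over $\eta\in\mathbb R$ of the length of $\{\xi:(\xi,\eta)\in E\}$.

**Lemma 2.1.** *(i) If $F$ is a real rational function of degree $O(1)$ and $c\in\mathbb R$, then*
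$$|\{|F-c|\le1,\ |F'|\ge A\}|\lesssim A^{-1},\qquad |\{|F-c|\le1,\ |F''|\ge A\}|\lesssim A^{-1/2}.$$

*(ii) Let $E\subset\mathbb R^2$ be bounded in $\xi$ and described by a Boolean combination of $O(1)$ polynomial inequalities of degree $O(1)$. Then $\mu(E)\le|E|+C\ell(E)$.*

**Proof.** Each set in (i) consists of $O(1)$ intervals, and on each of them the bound is elementary.

For (ii), let $m(\eta)$ be the length of the section at height $\eta$. By cell decomposition, $m$ is a semi-algebraic function of $\eta$ and of the coefficients of the polynomials. The fibres of a semi-algebraic family have a bounded number of components [5, Chapter 3]. Hence $\{m>a\}$ is a union of $O(1)$ intervals, and
$$\lambda^{-1}\#\big(\{m>a\}\cap\lambda^{-1}\mathbb Z\big)\le|\{m>a\}|+C.$$
Integration over $0<a<\ell(E)$ proves Lemma 2.1. ∎

**Lemma 2.2.** *Let $M\le N/16$. Then*
$$\|S(t)f_M\,S(t)g_N\|_{L^2([0,1]\times\mathcal C_\lambda)}\lesssim B\|f_M\|_2\|g_N\|_2,\qquad B^2=\frac MN+\frac{M^{1/2}}N+\frac1{N^2}.$$
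*If $M\le1$, the estimate also holds with $B^2=M$.*

**Proof.** Multiply by $\psi(t)$ and apply Plancherel's theorem and the Cauchy–Schwarz inequality. It suffices to show $\mu(E)\lesssim B^2$, uniformly in $\zeta$ and $c$, for
$$E=\{\zeta_1\in A_M:\ \zeta_2=\zeta-\zeta_1\in A_N,\ |R(\zeta_1,\zeta_2)-c|\le1\}.$$
On this set $|\xi_1|\le|\xi_2|/8$.

To bound the area, use the coordinates $\xi_1$ and $\theta=p_1-p$, whose Jacobian is $|\xi_1|\sim M$. By (1.3), $R=3\xi\xi_1\xi_2+3\xi\xi_1\theta^2/\xi_2$, and
$$\partial_{\xi_1}R=3\xi(\xi_2-\xi_1)+3\xi^2\theta^2/\xi_2^2\gtrsim N^2+\theta^2.$$
Therefore $|E|\lesssim M\int(N^2+\theta^2)^{-1}d\theta\lesssim M/N$.

Next fix $\eta_1$, and let $F(\xi_1)=\omega(\zeta_1)+\omega(\zeta_2)$. This is a sum of two Ostrovsky phases. By (1.4),
$$F'=3(\xi_1^2+p_1^2-\xi_2^2-p_2^2),\qquad F''=6\big(\xi-p_1^2/\xi_1-p_2^2/\xi_2\big).$$
In the degenerate region $|F'|\le N^2$ we have $p_1^2\ge p_2^2+\xi_2^2/2$, so
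$$|F''|\ge6\Big(\frac{\xi_2^2}{2|\xi_1|}-\frac98|\xi_2|\Big)\gtrsim\frac{N^2}{M}.$$
Lemma 2.1(i) gives $\ell(E)\lesssim N^{-2}+M^{1/2}/N$. The first claim follows from Lemma 2.1(ii).

Finally let $M\le1$. For fixed $\xi_1$, $R$ is quadratic in $\eta_1$ with leading coefficient of modulus $\gtrsim1/M$. So $\eta_1$ lies in two intervals of length $O(1)$, and $\mu(E)\lesssim M$. This proves Lemma 2.2. ∎

**Lemma 2.3.** *For every $N$,*
$$\|S(t)f_N\|_{L^4([0,1]\times\mathcal C_\lambda)}\lesssim\min(1,N^{1/4})\|f_N\|_2 .$$

**Proof.** By conjugation we may assume $\xi>0$ on the support. If $N\le1$, the last paragraph of the preceding proof applies to $(S(t)f_N)^2$ and gives the result.

Let $N\ge1$. After a finite splitting, assume $\xi\in[N,9N/8]$, where $N$ need no longer be dyadic. Put $h_j=|\hat f_N(\zeta_j)|$. Expanding $\int\psi|S(t)f_N|^4$, we must bound $\int h_1h_2h_3h_4$ over
$$\zeta_1+\zeta_2=\zeta_3+\zeta_4,\qquad|\omega(\zeta_1)+\omega(\zeta_2)-\omega(\zeta_3)-\omega(\zeta_4)|\le1 .$$
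Set
$$a=\xi_1-\xi_3,\qquad b=\xi_1-\xi_4,\qquad d_{ij}=|\xi_i-\xi_j|+|p_i-p_j|.$$
By the symmetry $3\leftrightarrow4$ we may restrict to
$$d_{14}+d_{23}\le d_{13}+d_{24}. \tag{2.1}$$

*Case 1: $|a|\ge1$ or $|b|\le4$.* Use $2h_1h_2h_3h_4\le h_1^2h_3^2+h_2^2h_4^2$. The region is invariant under the simultaneous exchange $1\leftrightarrow2$, $3\leftrightarrow4$. So it suffices to fix $\zeta_1,\zeta_3$ and show that the set $E$ of admissible $\zeta_2$ has $\mu(E)\lesssim1$. On $E$, the function $G(\zeta_2)=\omega(\zeta_4)-\omega(\zeta_2)$ is within $1$ of a constant, and $\xi_4-\xi_2=a$.

Put $d=d_{13}$. If $d=0$, then $E$ is at most a point, so assume $d>0$. The identity
$$\xi_1(p_1-p_3)-\xi_4(p_4-p_2)=a(p_2-p_3),$$
together with $|a|\le N/8$ and (2.1), gives $d/2\le d_{24}\le2d$. Hence $d_{23}\le3d$, and $(\xi_2,p_2)$ lies in a square of side $6d$. In these coordinates,
$$\partial_{p_2}G=-6\xi_2(p_4-p_2),\qquad \partial_{\xi_2}G=3a(\xi_2+\xi_4)+3(p_4-p_2)^2 .$$
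The first derivative has modulus $\gtrsim Nd$ where $|p_4-p_2|\ge|a|$, and the second has modulus $\gtrsim Nd$ elsewhere. The Jacobian is $\xi_2\sim N$. By Lemma 2.1(i) and Fubini's theorem, $|E|\lesssim N\cdot d\cdot(Nd)^{-1}=1$.

If $|a|<1$, then $|\xi_2-\xi_3|=|b|\le4$, so $\ell(E)\le8$. If $|a|\ge1$, differentiate in $\xi_2$ with $\eta_2$ fixed. By (1.4),
$$G''+\frac2{\xi_4}G'=6a\Big(2+\frac{\xi_2}{\xi_4}+\frac{p_2^2}{\xi_2\xi_4}\Big).$$
Thus $\max(|G'|,|G''|)\ge1$, and again $\ell(E)\lesssim1$. Lemma 2.1(ii) gives $\mu(E)\lesssim1$.

*Case 2: $|a|<1$ and $|b|>4$.* Discard (2.1), and use $2h_1h_2h_3h_4\le h_1^2h_2^2+h_3^2h_4^2$. The region is invariant under the simultaneous exchange $1\leftrightarrow3$, $2\leftrightarrow4$. So we fix $\zeta_1,\zeta_2$, put $\xi=\xi_1+\xi_2$, and consider the set $E$ of admissible $\zeta_3$. Since $|\xi_3-\xi_1|<1$, we have $\ell(E)\le2$.

Let $g(\xi_3)=R(\zeta_1,\zeta_2)-3\xi\xi_3\xi_4$. By (1.3), for fixed $\xi_3$ the admissible $\eta_3$ have length $\lesssim N^{1/2}|g(\xi_3)|^{-1/2}$. Moreover $|g'|=3\xi|b-a|\gtrsim N$. Integrating over $O(1)$ intervals of length at most $2$ gives $|E|\lesssim1$. Hence $\mu(E)\lesssim1$, which proves Lemma 2.3. ∎

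The next facts are proved in [8, Section 2]. Their proofs apply to any unitary group on a Hilbert space.

**Lemma 2.4.** *Let $u\in V$.*

*(i) We can write $u=\sum_{n\ge0}u^{(n)}$ in $L^\infty L^2$, where $S(-t)u^{(n)}$ is a step function with $O(4^n)$ steps and values of norm $O(2^{-n}\|u\|_V)$.*

*(ii) For $L>0$, $\|Q_{\le L}u\|_V\lesssim\|u\|_V$ and $\|Q_{>L}u\|_{L^2_{t,x,y}}\lesssim L^{-1/2}\|u\|_V$.*

In particular, if $u$ vanishes for $t\notin[0,1)$, we have the Besov-type bound
$$\sup_{L\ge1}L^{1/2}\|Q_Lu\|_{L^2}\lesssim\|u\|_V. \tag{2.2}$$
Testing increments against step functions also gives, for $F\in L^1L^2$,
$$\Big\|1_{[0,T)}\int_0^tS(t-t')F\,dt'\Big\|_V\lesssim\sup\Big|\int Fw\Big|. \tag{2.3}$$
The supremum is over $w$ vanishing for $t\notin[0,T)$ with $\|w\|_V\le1$. Conjugation preserves $V$ because $\omega$ is odd.

**Lemma 2.5.** *Let $I$ be a time interval of length one.*

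*(i) $\|u_N\|_{L^4(I\times\mathcal C_\lambda)}\lesssim\min(1,N^{1/4})\|u_N\|_V$.*

*(ii) If $M\le4N$ and $MN^2\ge1/2$, then $\|u_Mv_N\|_{L^2(I\times\mathcal C_\lambda)}\lesssim(M/N)^{1/8}\|u_M\|_V\|v_N\|_V$.*

*(iii) If $M\le1$, $N\ge16$, $L\ge1$ and $\nu=MN^2$, then*
$$\|S(t)f_M\,Q_Lv_N\|_{L^2(I\times\mathcal C_\lambda)}\lesssim N^{-1}\min(\nu^{1/2},\nu^{1/4})\|f_M\|_2\,L^{1/2}\|Q_Lv_N\|_{L^2}.$$

**Proof.** Normalize the $V$ norms to one and use Lemma 2.4(i). Applying Lemma 2.3 on each step gives $\|u_N^{(n)}\|_{L^4}\lesssim2^{-n/2}\min(1,N^{1/4})$. This proves (i), and also (ii) when $M>N/16$.

If $M\le N/16$, the hypotheses of (ii) imply $B\lesssim(M/N)^{1/4}$ in Lemma 2.2. Applying that lemma to each pair of steps, we get
$$\|u_M^{(n)}v_N^{(m)}\|_{L^2}\lesssim\min\big(B,2^{-(n+m)/2}\big)\le B^{1/2}2^{-(n+m)/4}.$$
Summation proves (ii).

For (iii), write $Q_Lv_N=\int_{|\sigma|\le2L}e^{it\sigma}S(t)g_\sigma\,d\sigma$, where $\int\|g_\sigma\|_2^2\,d\sigma\sim\|Q_Lv_N\|_{L^2}^2$. Apply Lemma 2.2, with $B^2=M$ when $\nu\le1$, and then the Cauchy–Schwarz inequality in $\sigma$. This proves Lemma 2.5. ∎

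## 3. Bilinear estimates

We prove two dyadic estimates and then sum them.

**Lemma 3.1.** *Let $N/2\le N'\le2N$, and let $u_M,v_N,w_{N'}\in V$ vanish for $t\notin[0,1)$.*

*(i) We have*
$$\sum_{M\le2N}\Big|\int u_Mv_Nw_{N'}\Big|\lesssim N^{-1}\Big(\sum_MM^{-1}\|u_M\|_V^2\Big)^{1/2}\|v_N\|_V\|w_{N'}\|_V .$$

*(ii) If $N\ge32$ and $f=P_{<1}f$, then*
$$\Big|\int S(t)f\;v_Nw_{N'}\Big|\lesssim N^{-1}\|f\|_2\|v_N\|_V\|w_{N'}\|_V .$$

**Proof.** Replace $w_{N'}$ by $w_{N'}/\psi$, which has comparable norm, and insert the factor $\psi(t)$ in the integrals. Since $\psi$ decays rapidly, Lemma 2.5 yields the corresponding bounds on the whole time axis for products multiplied by $\psi$. Normalize $\|v_N\|_V=\|w_{N'}\|_V=1$.

(i) Let $L=MNN'/4$. Put $u_M^*=Q_{>L}u_M$ if $MNN'\ge1$, and $u_M^*=u_M$ otherwise. In both cases $\|u_M^*\|_{L^2}\lesssim N^{-1}M^{-1/2}\|u_M\|_V$. By orthogonality,
$$\sum_M\Big|\int\psi u_M^*v_Nw_{N'}\Big|\le\sum_M\|u_M^*\|_{L^2}\|P_M(\psi v_Nw_{N'})\|_{L^2}\lesssim N^{-1}\Big(\sum_MM^{-1}\|u_M\|_V^2\Big)^{1/2}\|\psi v_Nw_{N'}\|_{L^2}.$$
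The last factor is $O(1)$ by Lemma 2.5(i).

It remains to treat $Q_{\le L}u_M$ when $MNN'\ge1$. Since $|R|\ge3MNN'>6L+1$, the integral with $Q_{\le L}$ on all three factors vanishes. So we are left with
$$\int\psi\,Q_{\le L}u_M\,Q_{>L}v_N\,w_{N'}+\int\psi\,Q_{\le L}u_M\,Q_{\le L}v_N\,Q_{>L}w_{N'} .$$
Put the factor with $Q_{>L}$ in $L^2$ and apply Lemma 2.5(ii) to the other two. Both terms are
$$\lesssim N^{-1}(M/N)^{1/8}M^{-1/2}\|u_M\|_V.$$
The Cauchy–Schwarz inequality in $M$ proves (i).

(ii) Decompose $f=\sum_{M<1}f_M$, $v_N=\sum_LQ_Lv_N$ and $w_{N'}=\sum_{L'}Q_{L'}w_{N'}$. Put $\nu=MN^2$. By (1.3), a term vanishes unless $\max(L,L')\gtrsim\langle\nu\rangle$. If $L\le L'$, Lemma 2.5(iii) and (2.2) bound it by
$$CN^{-1}\min(\nu^{1/2},\nu^{1/4})(L')^{-1/2}\|f\|_2 .$$
The case $L'<L$ is symmetric. Now
$$\sum_{L'\gtrsim\langle\nu\rangle}(L')^{-1/2}\log(2L')\lesssim\langle\nu\rangle^{-3/8},$$
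and $\min(\nu^{1/2},\nu^{-1/8})$ is summable over dyadic $\nu$. This proves Lemma 3.1. ∎

**Lemma 3.2.** *Let $s\ge-1/2$ and $T\le1$. Then $\mathcal N$ extends continuously to $X^s_T\times X^s_T$, and*
$$\|\mathcal N(u,v)\|_{X^s_T}=\|\mathcal N(u,v)\|_{Y^s_T}\le C_s\big(\|u\|_{X^{-1/2}_T}\|v\|_{X^s_T}+\|u\|_{X^s_T}\|v\|_{X^{-1/2}_T}\big).$$

**Proof.** Functions of bounded $\xi$-support are dense in $X^s_T$. They lie in $L^4$ by Lemma 2.5(i), so $\mathcal N$ is defined for them. We restrict to such functions and put $\sigma=s+1/2$. By (2.3) it suffices to bound
$$\sum_{N_3}N_3^{1/2}\langle N_3\rangle^{\sigma}\Big|\int uv\,w_{N_3}\Big|,\qquad\text{where }\sum_{N_3}\|w_{N_3}\|_V^2\le1 .$$
Split $u=z+u'$ with $z=S(t)P_{<1}u(0)$, and likewise $v=\tilde z+v'$.

Consider $u'_{N_1}v'_{N_2}$, with $N_1\le N_2$ by symmetry. The two largest of $N_1,N_2,N_3$ differ by a factor of at most $2$. If $N_3\ge N_1$, Lemma 3.1(i) bounds the contribution by
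$$C\|u'\|_{Y^{-1/2}_T}\sum_{N_2\sim N_3}N_2^{-1/2}\langle N_2\rangle^\sigma\|v'_{N_2}\|_V\|w_{N_3}\|_V.$$
If $N_3<N_1$, apply Lemma 3.1(i) with low-frequency factors $N_3^{1/2}w_{N_3}$. This gives
$$C\sum_{N_1\sim N_2}N_2^{-1}\langle N_2\rangle^\sigma\|u'_{N_1}\|_V\|v'_{N_2}\|_V .$$
Both expressions are $\lesssim\|u'\|_{Y^{-1/2}_T}\|v'\|_{Y^s_T}$.

By Lemma 3.1(ii), the terms $zv'_N$ with $N\ge32$ contribute at most $C\|z(0)\|_2\|v'\|_{Y^s_T}$. The terms $\tilde zu'_N$ with $N\ge32$ are treated in the same way.

Let $F$ be the sum of the remaining products. Its Fourier support lies in $|\xi|\le33$. Summing the factors $N^{1/4}$ in Lemma 2.5(i) gives $\|F\|_{L^2}\lesssim\|u\|_{X^{-1/2}_T}\|v\|_{X^{-1/2}_T}$. Its contribution is $\lesssim\sum_{N_3\le32}N_3^{1/2}\|F\|_{L^2}$. This proves Lemma 3.2. ∎

## 4. Proof of Theorem 1.1

We have $\|S(t)u_0\|_{X^s_1}\lesssim\|u_0\|_{H^{s,0}}$. By Lemma 3.2, $\mathcal N$ is bounded for the norm $\|\cdot\|_{X_1^{-1/2}}+\epsilon\|\cdot\|_{X_1^s}$, uniformly in $\epsilon>0$ and $\lambda$. Hence there is $\delta_s>0$, independent of $\lambda$, with the following property. If $u_0\in H^{s,0}(\mathcal C_\lambda)$ and $\|u_0\|_{H^{-1/2,0}}<\delta_s$, then for small $\epsilon$ the Picard iteration converges to a solution in $X^s_1$. This solution is analytic in the datum, Lipschitz for the $H^{-1/2,0}$ norm, and real if $u_0$ is real.

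For large data take a dyadic $K\ge1$. The scaling (1.2) maps $\mathcal C_1$ to $\mathcal C_{K^2}$, and
$$\|u_0^K\|_{H^{-1/2,0}}^2=\int\frac{|\hat u_0|^2}{K+|\xi|}\,d\mu .$$
For fixed $K$ it identifies $X^s_{K^{-3}}$ with $X_1^s$, with equivalent norms. We therefore obtain a solution on $[0,K^{-3}]$ whenever
$$\int\frac{|\hat u_0|^2}{K+|\xi|}\,d\mu<\delta_s^2 . \tag{4.1}$$
This condition is open, and it holds for large $K$ by dominated convergence.

For uniqueness, let $u\in X_T^{-1/2}$ be any solution. The $Y^{-1/2}$ norm is scale invariant, so
$$\|u^K\|_{X_1^{-1/2}}\lesssim\|u_0^K\|_{H^{-1/2,0}}+\|\mathcal N(u,u)\|_{Y^{-1/2}_{K^{-3}}}.$$
The last term tends to $0$ as $K\to\infty$. Indeed, this is clear for the Duhamel integral of $\partial_xF$ when $F\in L^2$ has bounded $\xi$-support, and $\mathcal N(u,u)$ is a limit of such integrals in $Y^{-1/2}_T$. Thus any two solutions with the same datum are small after rescaling, and Lemma 3.2 shows that they agree for a short time. The argument can be restarted at any time, so they agree on $[0,T]$. This proves Theorem 1.1. ∎

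We record one consequence. The solution map is analytic and commutes with spatial translations, which preserve (4.1). If $u_0\in H^\infty=\bigcap_kH^k$, its translates depend smoothly on the translation parameter, and so do those of $u$. Hence $u\in C([0,K^{-3}];H^\infty)$.

## 5. Proof of Theorem 1.2

In this section $K\ge1$ is real and $|\kappa|>K$. Put
$$\partial'=\partial_y-2\kappa\partial_x,\qquad\eta'=\eta-2\kappa\xi,\qquad r=\big(\xi^2+(p-2\kappa)^2\big)^{1/2},$$
$$\mathcal H=\partial_x^2-\partial',\qquad\mathcal T=\mathcal H^{-1}\partial_x .$$
The symbol of $\mathcal H$ is $-(\xi^2+i\eta')$. So $\mathcal H$ is injective on $L^2$, and $\mathcal H^{-1}\partial_x^2$ and $\mathcal H^{-1}\partial'$ have norm at most one on $L^2$. The operator $\mathcal T$ preserves real functions, and its symbol has modulus $1/r$.

For $j=0,1$ define
$$W_j=\big(j+|\xi|+(2K-|p|)_+\big)^{-1},\qquad\|f\|_{(j)}^2=\int W_j|\hat f|^2d\mu .$$
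Direct computation gives
$$\int_{|\kappa|>K}\frac{d\kappa}{j+r^2}\sim W_j,\qquad\frac1{j+r}\lesssim W_j,\qquad \frac1{K+|\xi|}\lesssim W_1\le W_0 . \tag{5.1}$$
To the datum we attach the quantities
$$\alpha(\kappa)^2=\int\frac{|\hat u_0|^2}{1+r^2}d\mu,\qquad\Lambda(\kappa)=1+\Big(\frac K{|\kappa|-K}\Big)^{1/2},\qquad\varepsilon_K^2=\int_{|\kappa|>K}\Lambda\alpha^2\,d\kappa .$$
By (5.1), $\alpha(\kappa)\lesssim\|u_0\|_{(1)}\lesssim\varepsilon_K$. Also $\int_{\mathbb R}\alpha^2d\kappa\sim\|u_0\|^2_{H^{-1/2,0}}$. By Fubini's theorem,
$$\frac1{K_0}\int_{K_0}^{2K_0}\varepsilon_K^2\,dK\lesssim\int_{|\kappa|>K_0}\alpha^2d\kappa .$$
Consequently, for every $u_0\in H^{-1/2,0}$,
$$\liminf_{K\to\infty}\varepsilon_K=0. \tag{5.2}$$

**Lemma 5.1.** *Uniformly in $|\kappa|\ge1$, we have $\mu\{r\le\rho\}\lesssim\rho^3$ and*
$$\|\mathcal Tf\|_3\lesssim\|r^{-1/2}\hat f\|_2\lesssim\|f\|_{3/2},\qquad\|\mathcal Tf\|_2\lesssim\|f\|_{6/5}.$$

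**Proof.** If $r\le\rho$, then $|\xi|\le\rho$ and $|\eta'|\le\rho^2$. Suppose first that $\rho\le|\kappa|$. Then $0<|\eta|\le3|\kappa|\rho$, and for each $\eta$ the variable $\xi$ lies in an interval of length $\rho^2/|\kappa|$. So the measure is at most $6\rho^3$. If $\rho>|\kappa|\ge1$, then $|\eta|\le3\rho^2$, and the measure is again $O(\rho^3)$.

Thus $r^{-\sigma}\in L^{3/\sigma,\infty}(\mu)$, with bounded norm. The Hausdorff–Young and Hölder inequalities in Lorentz spaces give
$$\|f\|_a\lesssim\|\hat f\|_{L^{a',2}}\lesssim\|r^\sigma\hat f\|_2,\qquad \sigma=3\Big(\frac12-\frac1a\Big),\quad 2<a<\infty .$$
The cases $a=3$ and $a=6$, together with their duals, prove Lemma 5.1. ∎

**Lemma 5.2.** *There are absolute constants $\delta,C>0$ with the following property. Let $u\in C([0,t_1];H^\infty)$ be a real solution, and put $D(t)=\|u(t)-S(t)u_0\|_{(0)}$. If $\varepsilon_K\le\delta$ and $D\le\delta$ on $[0,t_1]$, then*
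$$D(t)\le Ce^{Ct}\varepsilon_K\qquad(0\le t\le t_1).$$

**Proof.** Fix $\kappa$. Let $\Pi$ be the Fourier projection to $\{r\le1\}$, and put
$$z=S(t)\Pi u_0,\qquad q=u-z,\qquad g=\mathcal Tq .$$
The function $z$ is real, with Fourier support in $|\xi|,|\eta'|\le1$. By Lemma 5.1,
$$\|z\|_2+\|\hat z\|_{L^1(\mu)}+\|z\|_\infty+\|z_x\|_\infty\lesssim\alpha\lesssim\delta .$$
Since $q=(u-S(t)u_0)+S(t)(1-\Pi)u_0$, (5.1) gives
$$\|g\|_3+\|q\|_{(1)}\lesssim\delta,\qquad\|\mathcal TS(t)(1-\Pi)u_0\|_2\lesssim\alpha. \tag{5.3}$$

*Step 1: the Miura variable.* We have $|\xi|/r\le1$ and $|\omega|/r\le C_\kappa(1+|\zeta|)^2$, while $r>1$ on the Fourier support of $q(0)$. Duhamel's formula therefore shows that $g\in C^1([0,t_1];H^k)$ for all $k$, and
$$\mathcal Hg_t=(6qq_x-q_{xxx})_x-3q_{yy}+\partial_x^2(6zq+3z^2). \tag{5.4}$$
By Lemma 5.1,
$$\|\mathcal T(v\phi)\|_3\lesssim\|v\|_3\|\phi\|_3,\qquad \|\mathcal T(v\phi)\|_2\lesssim\|v\|_3\|\phi\|_2.$$
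For small $\delta$, contraction in the norm $\|\cdot\|_3+\epsilon\|\cdot\|_2$ yields a unique real solution of
$$v=g-\mathcal T(v^2)$$
with $\|v\|_3\lesssim\delta$. It satisfies $\|v\|_2\sim\|g\|_2$. The map $g\mapsto v$ is analytic in $L^2\cap L^3$ and commutes with translations. Hence $v(t)\in H^\infty$ and $v\in C^1([0,t_1];L^2)$.

The operator $A\phi=\phi+2\mathcal T(v\phi)$ is invertible on $L^2$, with $\|A^{-1}\|\le2$. We have $Av_t=g_t$ and
$$\mathcal L\phi:=\mathcal HA\phi=\mathcal H\phi+2(v\phi)_x .$$

*Step 2: the equation for $v$.* Put $w=v_x+v^2-q$. Then $w\in H^\infty$ and $w_x=\partial'v$. Define
$$F=-v_{xxx}-3(w+2\kappa v)_y+6(v^2-w)v_x .$$
The Miura identity reads
$$\mathcal LF=(6qq_x-q_{xxx})_x-3q_{yy}. \tag{5.5}$$
To check it, put $\phi=v+\kappa$, $\theta=w+2\kappa v+\kappa^2$ and $m=\phi_x+\phi^2$. Then $q=m-\theta$ and $\theta_x=\phi_y$, and both sides of (5.5) equal
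$$(6mm_x-m_{xxx})_x+(\theta_{xx}-6m\theta)_{xx}+6\theta\theta_{xx}-6\phi\theta_{xy}-3\theta_{xxy}+3\theta_{yy}.$$
Integration by parts, using $(w+2\kappa v)_x=v_y$ and $w_x=\partial'v$, gives $\int vF=0$.

Next, substituting $q=v_x+v^2-w$, we find
$$\partial_x^2(zq)=\mathcal L(zv_x)+\partial_x(z_xv^2)+\partial'(zv_x)-\partial_x^2(zw).$$
Together with (5.4) and (5.5), this gives
$$A(v_t-F-6zv_x)=3\mathcal H^{-1}\partial_x^2(z^2)+6\mathcal T(z_xv^2)+6\mathcal H^{-1}\big[\partial'(zv_x)-\partial_x^2(zw)\big]. \tag{5.6}$$

*Step 3: the error terms.* The first two terms on the right of (5.6) have $L^2$ norms $O(\alpha^2)$ and $O(\alpha\|v\|_2)$. In the last term, split $v$ and $w$ at $|\xi|=4$.

For the high-frequency parts use $\hat w=(\eta'/\xi)\hat v$. The bracket has Fourier transform
$$c\int\Big(\frac{\xi^2\eta_1'}{\xi_1}-\eta'\xi_1\Big)\hat z(\zeta-\zeta_1)\hat v(\zeta_1)\,d\mu(\zeta_1),$$
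where $|\xi_1|\ge4$, $|\xi-\xi_1|\le1$ and $|\eta'-\eta_1'|\le1$. The factor in parentheses is $O(\xi^2+|\eta'|)$. So this part contributes $O(\|\hat z\|_{L^1}\|v\|_2)=O(\alpha\|v\|_2)$.

For the low-frequency parts write
$$P_{<4}w=P_{<4}v_x+P_{<4}(v^2)-P_{<4}q.$$
The terms containing $P_{<4}v_x$ contribute $O(\alpha\|v\|_2)$. So does the term containing $P_{<4}(v^2)$: its output has $|\xi|\le5$, and
$$\|\mathcal T(zP_{<4}(v^2))\|_2\lesssim\|z\|_\infty\|v^2\|_{6/5}\lesssim\alpha\|v\|_2 .$$
Here we used the boundedness of $P_{<4}$ on $L^{6/5}$.

It remains to estimate $\mathcal H^{-1}\partial_x^2(zP_{<4}q)$. For $|\xi|\le5$, the symbol of $\mathcal H^{-1}\partial_x^2$ is $O(\langle\eta'\rangle^{-1})$. Multiplication by $z$ changes $\eta'$ by at most one. For each $\xi$, the function $\hat z(\xi,\cdot)$ is supported in an interval of length $2$, so $\|\hat z\|_{L^2_\xi L^1_\eta}\lesssim\alpha$. The inequalities of Young and Cauchy–Schwarz give
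$$\|\mathcal H^{-1}\partial_x^2(zP_{<4}q)\|_2\lesssim\alpha\,\big\|1_{|\xi|<4}\langle\eta'\rangle^{-1}\hat q\big\|_{L^1_\xi L^2_\eta}\lesssim\alpha\|q\|_{(1)}\Big(\int_{-4}^4\sup_\eta\frac{1}{W_1\langle\eta'\rangle^2}\,d\xi\Big)^{1/2}.$$
If $|p|<2K$, then $|p-2\kappa|\ge\max(2K-|p|,\,|\kappa|-K)$. Since $\eta'=\xi(p-2\kappa)$, it follows that
$$\frac{(2K-|p|)_+}{\langle\eta'\rangle^2}\le\min\Big(2K,\ \frac1{\xi^2(|\kappa|-K)}\Big).$$
The integral above is therefore $O(\Lambda)$. By (5.3), this term contributes $O(\alpha\Lambda^{1/2})$.

*Step 4: conclusion.* We have $\int vF=0$ and $\int zvv_x=-\frac12\int z_xv^2$. Since $\alpha\lesssim1$ and $\|A^{-1}\|\le2$, (5.6) yields
$$\frac d{dt}\|v\|_2^2\lesssim\|v\|_2^2+\Lambda\alpha^2 .$$
By (5.3), $\|v(0)\|_2\lesssim\alpha$. Gronwall's inequality, $\|v\|_2\sim\|g\|_2$ and (5.3) now give
$$\|\mathcal T(u(t)-S(t)u_0)\|_2^2\lesssim e^{Ct}\Lambda(\kappa)\alpha(\kappa)^2,$$
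with constants independent of $\kappa$ and $K$. Integrating over $|\kappa|>K$ and using (5.1) proves Lemma 5.2. ∎

We can now prove Theorem 1.2. Fix a real $u_0\in H^{s,0}$ and $T>0$. By (5.2), choose $K$ so that $e^{CT}\varepsilon_K$ is sufficiently small compared with $\delta$ and $\delta_s$. Let $K'\in[K,2K)$ be dyadic.

Let $u_0^n$ be the Fourier truncation of $u_0$ to $|\xi|+|\eta|\le n$, and let $u^n$ be the corresponding smooth solution. Truncation does not increase $\varepsilon_K$. The function $D$ associated with $u^n$ vanishes at $t=0$. It is continuous by Duhamel's formula, because $W_0\xi^2\le|\xi|$. By Lemma 5.2 and a continuity argument, $D(t)\le Ce^{Ct}\varepsilon_K$ as long as $u^n$ exists and $t\le T$. Then (5.1) gives
$$\int\frac{|\widehat{u^n}(t)|^2}{K'+|\xi|}\,d\mu\lesssim D(t)^2+\varepsilon_K^2,$$
and by the choice of $K$ the left side is at most $\delta_s^2/4$. By (4.1), every $u^n$ extends to $[0,T]$ in steps of the fixed length $(K')^{-3}$.

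On each of these finitely many steps the solution map is Lipschitz in $H^{-1/2,0}$. By induction on the steps, $u^n$ converges to a solution $u$ with datum $u_0$, which satisfies (4.1) with $K'$ at the beginning of every step. By Section 4, $u$ remains in $H^{s,0}$. Near $u_0$, the solution map on $[0,T]$ is obtained by composing finitely many analytic maps. Since $T$ is arbitrary and the equation is reversible, this proves Theorem 1.2. ∎

## 6. Appendix

**Example** (high × high → high interaction). Let $N$ be a large integer. Put
$$\Omega=[N,2N]\times[0,N^2],\qquad\hat f=1_\Omega+1_{-\Omega}.$$
Then $f$ is real and $\|f\|_{H^{s,0}}\sim N^{s+3/2}$.

Let $\zeta\in[5N/2,7N/2]\times[N^2/2,3N^2/2]$. Only pairs $\zeta_1,\zeta_2\in\Omega$ contribute at this frequency, and the corresponding $\zeta_1$ form a set of measure $\gtrsim N^3$. By (1.3), $|R|\le C_0N^3$ on this set. At the time $t=(C_0N^3)^{-1}$ we therefore have
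$$\big|\mathcal F_{x,y}\,\mathcal N(Sf,Sf)(t,\zeta)\big|\gtrsim N\int\!\!\int_0^t\cos(t'R)\,dt'\,d\mu(\zeta_1)\gtrsim N .$$
Consequently
$$\frac{\|\mathcal N(Sf,Sf)(t)\|_{H^{s,0}}}{\|f\|^2_{H^{s,0}}}\gtrsim\frac{N^{s+5/2}}{N^{2s+3}}=N^{-s-1/2}.$$
For $s<-1/2$ this ratio is unbounded, and $t\le T$ for large $N$. The second derivative of the solution map at $0$ in the direction $f$ is $2\mathcal N(Sf,Sf)$, so a $C^2$ extension would keep the ratio bounded. This proves Theorem 1.3. ∎
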